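\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{cor}[theo]{Corollary}

\def \A {\mathcal A}
\def \Z {\mathbb Z}
\def \Q {\mathbb Q}
\def \C {\mathbb C}
\def \F {\mathbb F}
\def \P {\mathbb P}

\begin{document}

\title{Ordinary Primes for Abelian Varieties at Roots of Unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Take a one-parameter family of abelian varieties over $\Q$ with full symplectic monodromy, and specialize the parameter to a root of unity of large prime order $n$. We show that, for all rational primes $p$ outside a set of upper density $O(n^{-c})$, the resulting variety is ordinary at every place above $p$. For each $g \geq 3$, Weil restriction then gives explicit abelian varieties over $\Q$ that have a positive lower density of ordinary primes and whose geometric factors have monodromy group $GSp_{2g}$. The proof uses Pad\'e approximation for the Gauss--Manin connection.
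\end{abstract}

\maketitle

A conjecture attributed to Serre says that an abelian variety over a number field has ordinary reduction at a positive density of primes. For abelian surfaces this is a theorem of Katz \cite[pp.~370--372]{ogus}, and Sawin \cite{sawin} found the exact density. Noot \cite{noot}, Pink \cite{pink}, Fit\'e \cite{fite}, Wang and Zhang \cite{wz}, and Cantoral Farf\'an, Li, Mantovan, Pries, and Tang \cite{clmpt} proved further cases, in which the monodromy group is small or there are extra endomorphisms. The common idea is that non-ordinary reduction forces some normalized Frobenius trace to be a bounded integer, so that Chebotarev's theorem applies. This breaks down when the monodromy group is $GSp_{2g}$ and $g \geq 3$, because the middle coefficient of the Frobenius polynomial has size $p^{g/2}$, and divisibility by $p$ leaves it unboundedly many values. As far as I know, positive density has not been proved for any abelian variety with such a factor.

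Here we prove it for infinitely many of them, for every $g$, with lower density as close to $1$ as we like. They are the Weil restrictions to $\Q$ of the fibers of a family at roots of unity. This falls short of the conjecture for the fibers themselves: we get no information about the primes that split completely in the cyclotomic field, so the case of a geometrically simple threefold with monodromy group $GSp_6$ remains open.

The auxiliary polynomial and the Wronskian in the proof come from Siegel's method for $G$-functions \cite{bombieri, andre}. The way we count zeros modulo $p$ is that of Stepanov's method, which Heath-Brown \cite{hb} applied to a polynomial solution of a differential equation. Wang, Yi, and Zhang \cite{wyz} recently used Diophantine approximation in a different way, through $q$-expansions, to show that a positive proportion of primes are ordinary for Ramanujan's cusp form.

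\vspace{10pt}

Let $U = \operatorname{Spec} \Q[t, 1/\Delta]$, where $\Delta \in \Z[t]$ is nonzero, and let $\A \to U$ be a polarized abelian scheme of relative dimension $g\geq 1$. Assume that the monodromy of $\pi_1(U(\C))$ on the first cohomology of a fiber is Zariski dense in $Sp_{2g}$. Put $d = g(g+1)/2$. The family has a reduction modulo all but finitely many primes $p$. For these $p$, let $b_n(p)$ be the number of $z \in \overline{\F}_p$ such that $z^n=1$, $\Delta(z) \neq 0$, and the fiber $\A_z$ is not ordinary. All densities are natural densities.

\begin{theo}\label{main} There is a constant $C$, depending only on $\A$, such that for all $n \geq 2$ and $0 < \beta \leq 1$, the set of primes $p$ with $b_n(p) \geq \beta n$ has upper density at most
\[ \frac{C \log n}{\beta^{d+2}\, n}. \]
\end{theo}

\begin{proof} We construct one nonzero integer of controlled size that is divisible by every such prime in an interval $(X/2,X]$. The letter $c$ denotes positive constants that depend only on $\A$ and may change from line to line.

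\smallskip

\emph{The connection.} Let $H = H^1_{dR}(\A/U)$, and let $\nabla$ be the action of $d/dt$ under the Gauss--Manin connection. The polarization gives a horizontal symplectic form on $H$, for which the Hodge subbundle is Lagrangian. Since $\Q[t,1/\Delta]$ is a principal ideal domain, $H$ has a symplectic basis $e_1,\dots,e_{2g}$ such that $e_1,\dots,e_g$ span the Hodge subbundle. After replacing $\Delta$ by an integer multiple of a power of $\Delta$, we may assume that the matrix whose columns are the $\Delta \nabla e_a$ lies in $\mathfrak{sp}_{2g}(\Z[t])$.

We use the theorem that Gauss--Manin connections satisfy Galochkin's condition \cite[Chapter IV, \S5 and Chapter V, Appendix]{andre}. It says that there are positive integers $q_j \leq c^j$ with
\begin{equation}\label{galochkin} q_j \, \frac{\Delta^i \nabla^i e_a}{i!} \in \bigoplus_{b=1}^{2g} \Z[t] e_b \qquad (0 \leq i \leq j,\ 1 \leq a \leq 2g). \end{equation}

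Over any field, call an element of $\wedge^g$ of the standard symplectic space a \emph{Lagrangian vector} if it is the wedge product of a basis of a Lagrangian subspace. The Lagrangian vectors form one orbit of $Sp_{2g}$. Let $L_m$ be the group of forms of degree $m$ on $\wedge^g \Z^{2g}$ with integer coefficients, modulo those that vanish on all complex Lagrangian vectors. Because $Sp_{2g}$ is smooth over $\Z$, a form of the latter kind vanishes on the Lagrangian vectors over every field. So elements of $L_m$ can be evaluated at Lagrangian vectors in any characteristic.

The group $L_m$ is free. A Lagrangian vector $s$ is a highest weight vector, so the powers $s^m$ span an irreducible representation of $Sp_{2g}(\C)$, and $L_m \otimes \C$ is its dual. By Weyl's dimension formula, the rank of $L_m$ is
\[ r_m = \prod_{1 \leq i \leq j \leq g} \frac{2m+i+j}{i+j}. \]
This product has $d$ factors, so for $m \geq 1$ we have
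\begin{equation}\label{ranks} r_m \leq (m+1)^d, \qquad r_m - r_{m-1} \leq \frac{d}{m}\, r_m. \end{equation}
Let $\omega \in L_1$ be the coefficient of $e_{g+1} \wedge \dots \wedge e_{2g}$. Multiplication by $\omega$ is injective, since the complex Lagrangian vectors form an irreducible variety. Let $L'_m$ be the saturation of $\omega L_{m-1}$ in $L_m$. Then $L_m/L'_m$ is free of rank $r_m - r_{m-1}$.

The connection on $H$ induces a connection on $L_m \otimes \Q(t)$, of the form
\[ \nabla P = P' + \Delta^{-1} A_m P, \]
where $A_m \in \operatorname{End}(L_m)[t]$ has degree at most $c$. Write $P_j = \Delta^j \nabla^j P$. Then
\begin{equation}\label{recursion} P_{j+1} = \Delta P_j' - j \Delta' P_j + A_m P_j, \end{equation}
so $P_j \in L_m[t]$ whenever $P \in L_m[t]$. For such a $P$, and any horizontal Lagrangian vector $s$ over $\F_p(t)$, the chain rule gives
\begin{equation}\label{chain} P_j(s) = \Delta^j \left( \frac{d}{dt} \right)^j P(s). \end{equation}

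A $\nabla$-stable subspace of $L_m \otimes \Q(t)$ gives a monodromy-stable subspace of $L_m \otimes \C$ of the same dimension. By Zariski density and irreducibility, it is zero or everything. Hence
\begin{equation}\label{cyclic} P \neq 0 \ \Longrightarrow\ P_0, \dots, P_{r_m-1} \text{ is a basis of } L_m \otimes \Q(t). \end{equation}

\smallskip

\emph{Reduction modulo $p$.} We claim that there is a constant $c_1 \geq 1$ such that, for every large $p$, there is a horizontal Lagrangian vector $s$ over $\F_p(t)$ with these two properties:

\begin{itemize}
\item[(a)] The coordinates of $s$ are polynomials of degree at most $c_1 p$.
\item[(b)] For $z \in \overline{\F}_p$ with $\Delta(z) \neq 0$, the vector $s(z)$ is Lagrangian, and $\omega(s(z)) = 0$ if $\A_z$ is not ordinary.
\end{itemize}

In characteristic $p$, Frobenius defines a $p$-linear map from $H^1(\A,\mathcal O)$ to the horizontal sections of $H^1_{dR}$. On each geometric fiber it is injective with Lagrangian image, the conjugate filtration. Its composite with the projection to $H^1(\A,\mathcal O)$ is the Hasse--Witt map; see \cite[\S2.3]{katz}. Let $s_0$ be the wedge product of the images of the classes of $e_{g+1},\dots,e_{2g}$. Then $s_0$ is horizontal and has coordinates in $\F_p[t,1/\Delta]$. The function $h = \omega(s_0)$ is the determinant of the Hasse--Witt matrix, so $s_0$ satisfies (b).

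To bound the poles of $h$, recall that $H^1(\A,\mathcal O)$ is the Lie algebra of the dual abelian scheme, and that the Hasse--Witt map is its $p$th power operation \cite[\S15]{mumford}. The N\'eron model of the dual over $\P^1_{\Q}$ spreads out to a smooth commutative group scheme over $\P^1_{\Z[1/M]}$ for some $M$. Its Lie algebra $\mathfrak g$ is a vector bundle, and the $p$th power operation on $\mathfrak g/p\mathfrak g$ is defined over all of $\P^1_{\F_p}$. Now $e_{g+1}\wedge \dots \wedge e_{2g}$ is a fixed rational section of $\det \mathfrak g$. If, modulo $p$, it is $u$ times a local generator, then $h$ is $u^{p-1}$ times a regular function. So all poles of $h$ on $\P^1$ have order at most $cp$.

Thus there is an integer $a$, independent of $p$, such that $s_1 = \Delta^{ap} s_0$ has $\omega(s_1)$ a polynomial of degree at most $cp$. The vector $s_1$ is still horizontal. By \eqref{cyclic} with $P = \omega$, each coordinate function in $L_1$ is a linear combination of the $\nabla^j \omega$, $j<r_1$, with fixed coefficients in $\Q(t)$. By \eqref{chain}, for large $p$ the coordinates of $s_1$ are the same combinations of the derivatives of $\omega(s_1)$. So their poles have order at most $c$ at the roots of $\Delta$ and at most $cp$ at infinity. They have no other poles, and $s = \Delta^p s_1$ satisfies (a) and (b).

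\smallskip

\emph{The auxiliary polynomial.} Fix $n$ and $\beta$. We may assume that $\beta^2 n \geq 40 c_1 d$, since otherwise the stated bound exceeds $1$ for a suitable $C$. Let $X$ be large in terms of $\A$, $n$, and $\beta$. Constants implied by $O(\cdot)$ may depend on these three as well. Put
\[ m = \left\lceil \frac{4d}{\beta} \right\rceil, \qquad r = r_m, \qquad T = \left\lfloor \frac{2 c_1 m X}{\beta n} \right\rfloor + 1, \qquad k = \left\lfloor \frac{\beta n T}{2} \right\rfloor. \]
Then $m \leq 5d/\beta \leq n$, and
\begin{equation}\label{parameters} T \leq \frac{10 c_1 d X}{\beta^2 n} + 1 < \frac X2, \qquad k + c_1 m X < \beta n T. \end{equation}
We look for a nonzero $P \in L_m[t]$ of degree at most $k$ with
\begin{equation}\label{pade} P_j \in L'_m[t] + (t^n-1) L_m[t] \qquad (0 \leq j < T). \end{equation}
This is a linear system with $r(k+1) > r \beta n T/2$ unknowns. By \eqref{ranks}, the number of equations is $nT(r_m - r_{m-1}) \leq r \beta n T/4$.

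We estimate its coefficients. Extend a basis of $L'_m$ to a basis of $L_m$, and let $|P|$ be the sum of the absolute values of the coefficients of $P$ in this basis. By \eqref{recursion}, $P_j$ has degree at most $k + cj$, and once $X$ is large we have $|P_{j+1}| \leq c n T |P_j|$ for $j<T$. Since $T^j/j! \leq e^T$, it follows that
\[ |P_j|/j! \leq (cn)^T |P| \qquad (j<T). \]

For the denominators, identify $H$ with its dual by the symplectic form. Then $L_m[t]$ is a quotient of the $gm$-th tensor power of $\bigoplus \Z[t] e_a$, compatibly with the connections. By the Leibniz rule, $\Delta^j \nabla^j/j!$ sends $t^b e_{a_1} \otimes \dots \otimes e_{a_{gm}}$ to
\[ \sum_{j_0 + \dots + j_{gm} = j} \binom{b}{j_0} \Delta^{j_0} t^{b-j_0} \bigotimes_{i=1}^{gm} \frac{\Delta^{j_i} \nabla^{j_i} e_{a_i}}{j_i!}. \]
For $j<T$, the $i$th largest of $j_1,\dots,j_{gm}$ is at most $T/i$. So \eqref{galochkin} shows that $Q P_j/j! \in L_m[t]$, where
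\[ Q = \prod_{i=1}^{gm} q_{\lfloor T/i \rfloor} \leq c^{T(1+\log (gm))} \leq n^{cT}. \]

The group $(L_m/L'_m) \otimes \Z[t]/(t^n-1)$ is torsion-free, so \eqref{pade} is equivalent to the vanishing of the images of the $QP_j/j!$ in it. Passing to this quotient does not increase $|\cdot|$. In this form the equations have integer coefficients of absolute value at most $n^{cT}$. There are at least twice as many unknowns as equations, so Siegel's lemma gives a nonzero integer solution with entries at most $r(k+1) n^{cT}$ in absolute value. Hence there is a nonzero $P$ satisfying \eqref{pade} with
\begin{equation}\label{height} \log |P| \leq c\, T \log n + O(\log X). \end{equation}

\smallskip

\emph{Divisibility.} Let $W \in \Z[t]$ be the determinant of $P_0,\dots,P_{r-1}$ in our basis of $L_m$. It is nonzero by \eqref{cyclic}. For $j<r$ we have $\log |P_j| \leq \log |P| + O(\log X)$. So, by \eqref{ranks}, \eqref{parameters}, and \eqref{height}, any nonzero coefficient $w$ of $W$ satisfies
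\begin{equation}\label{size} \log |w| \leq c\, r T \log n + O(\log X) \leq \frac{c \log n}{\beta^{d+2}\, n} X + O(\log X). \end{equation}

Let $p \in (X/2,X]$ be a prime with $b_n(p) \geq \beta n$, and let $s$ be the vector constructed above. By (a) and \eqref{parameters}, $P(s) \in \F_p[t]$ has degree less than $\beta n T$. Let $z$ be one of the roots of unity counted by $b_n(p)$. Then $\omega(s(z)) = 0$ by (b). As $X$ is large, $p$ does not divide the index of $\omega L_{m-1}$ in $L'_m$, so every element of $L'_m$ vanishes at $s(z)$. By \eqref{pade}, $P_j(s)$ vanishes at $z$ for all $j<T$. Since $\Delta(z) \neq 0$ and $T<p$, equation \eqref{chain} shows that $P(s)$ vanishes at $z$ to order at least $T$.

This gives at least $\beta n T$ zeros counted with multiplicity, so $P(s)=0$. By \eqref{chain} again, $P_j(s)=0$ for every $j$. Evaluation at $s$ is a nonzero linear form on $L_m \otimes \F_p(t)$, because it does not kill the $m$th power of a coordinate that is nonzero at $s$. So $P_0,\dots,P_{r-1}$ are linearly dependent modulo $p$, and $p$ divides $w$.

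Therefore at most $\log|w| / \log(X/2)$ primes in $(X/2,X]$ have $b_n(p) \geq \beta n$. Inserting \eqref{size} and summing over dyadic intervals proves the theorem. \end{proof}

The non-ordinary fibers modulo $p$ come in orbits under Frobenius, and when $n$ is prime these orbits are usually long. So Theorem \ref{main} usually leaves no room for even one of them.

\begin{cor}\label{restriction} Let $n$ be a prime with $\Delta(\zeta_n) \neq 0$, where $\zeta_n$ is a primitive $n$th root of unity. Let $A_n$ be the fiber of $\A$ at $\zeta_n$, an abelian variety over $\Q(\zeta_n)$. For every $\epsilon>0$, the set of rational primes $p$ such that $A_n$ is ordinary at all places above $p$ has lower density at least
\[ 1 - C_\epsilon\, n^{-\frac{1}{d+3}+\epsilon}, \]
where $C_\epsilon$ depends only on $\A$ and $\epsilon$. The same bound holds for the set of ordinary primes of the Weil restriction of $A_n$ to $\Q$. \end{cor}

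\begin{proof} For all but finitely many $p$, the reduction of the Weil restriction is geometrically the product of the $\A_z$ over the primitive $n$th roots of unity $z \in \overline{\F}_p$. These $\A_z$ are also the geometric reductions of $A_n$ at the places above $p$. So it suffices to bound the upper density of the primes for which some such $\A_z$ is not ordinary.

If $\A_z$ is not ordinary, neither is its conjugate $\A_{z^p}$. Thus $b_n(p)$ is at least the order of $p$ in $(\Z/n\Z)^\times$. Take $\beta = n^{-1/(d+3)}$. By Theorem \ref{main}, the primes with $b_n(p) \geq \beta n$ have upper density at most $C \beta \log n$. The cyclic group $(\Z/n\Z)^\times$ has at most $\tau(n-1) \beta n$ elements of order less than $\beta n$, where $\tau$ counts divisors. By the prime number theorem in arithmetic progressions, the primes in these classes have density at most $2 \tau(n-1) \beta$. The result follows, since $\log n$ and $\tau(n-1)$ are both $O_\epsilon(n^\epsilon)$. \end{proof}

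The primes $p \equiv 1 \pmod n$ have density $1/(n-1)$, which is smaller than the bound of Theorem \ref{main} by a factor of order $\log n$ even for fixed $\beta$. This is why the argument does not reach the primes of degree one of $\Q(\zeta_n)$.

To see that Corollary \ref{restriction} covers varieties beyond the range of the $\ell$-adic method, we need a family whose fibers at roots of unity have the largest possible monodromy group.

\begin{theo}\label{explicit} Let $g \geq 2$, and let $q$ be a prime not dividing $6(2g-1)$. For a prime $n$ not dividing $6q$, let $J_n$ be the Jacobian of the curve
\[ y^2 = x^{2g+1} + 2q x^{2g} + 6x^2 + 6q \zeta_n \]
over $\Q(\zeta_n)$, and let $B_n$ be its Weil restriction to $\Q$. Then:

\begin{itemize}

\item The geometric endomorphism ring of $J_n$ is $\Z$, and its $\ell$-adic monodromy group is $GSp_{2g}$ for all large $\ell$.

\item The set of ordinary primes of $B_n$ has lower density
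\[ 1 - O_{g,q,\epsilon}\left( n^{-\frac{2}{g^2+g+6}+\epsilon} \right). \]

\end{itemize}

In particular, this lower density is positive for all but finitely many $n$. \end{theo}

\begin{proof} Write $f_t(x) = x^{2g+1} + 2qx^{2g} + 6x^2 + 6qt$. Let $\zeta$ be any root of unity of order prime to $6q$, allowing $\zeta=1$, and let $K = \Q(\zeta)$. The primes $2$, $3$, and $q$ are unramified in $K$.

At a place above $2$, the polynomial $f_\zeta$ is Eisenstein, so its Galois group over $K$ is transitive. At a place above $3$ it is the product of a linear factor and an Eisenstein factor of degree $2g$, so the group is doubly transitive. At a place above $q$ it reduces to $x^2(x^{2g-1}+6)$. The second factor is separable and the first lifts to an Eisenstein quadratic, so inertia acts by a transposition. Hence the Galois group is $S_{2g+1}$.

Zarhin \cite{zarhin} proved that, in characteristic zero, the Jacobian of $y^2=f(x)$ has geometric endomorphism ring $\Z$ if $f$ has degree at least $5$ and its Galois group is the full symmetric group. This applies to $f_\zeta$. Moreover, at a place above $q$ the curve $y^2=f_\zeta(x)$ reduces to an irreducible curve with one node, so its Jacobian has semistable reduction of toric dimension one. Hall \cite{hall} proved that, for an abelian variety over a number field with these two properties, the Galois action on the $\ell$-torsion has image $GSp_{2g}(\F_\ell)$ for all large $\ell$. For $\ell \geq 5$, no proper closed subgroup of $Sp_{2g}(\Z_\ell)$ surjects onto $Sp_{2g}(\F_\ell)$. Applying this to the closure of the commutator subgroup of the $\ell$-adic image, we see that the $\ell$-adic monodromy group is $GSp_{2g}$ for all large $\ell$. This proves the first assertion.

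Now let $\A$ be the family of Jacobians of $y^2 = f_t(x)$, over the locus where the discriminant of $f_t$ is nonzero. The polynomial $f_0/x^2$ is separable and nonzero at $0$, as one sees modulo $q$. So the curve at $t=0$ is irreducible with one node, and by the Picard--Lefschetz formula the geometric monodromy of $\A$ is infinite. Its Zariski closure over $\Q_\ell$ is normalized by the Galois image of the fiber at $t=1$, which for large $\ell$ is Zariski dense in $GSp_{2g}$. The only infinite normal algebraic subgroup of $Sp_{2g}$ is $Sp_{2g}$ itself, so $\A$ satisfies our hypothesis on the monodromy. The second assertion is then Corollary \ref{restriction}, as $d+3 = (g^2+g+6)/2$. \end{proof}

For example, the Jacobian of the genus three curve $y^2 = x^7 + 14x^6 + 6x^2 + 42\zeta_n$, for $n>7$ prime, is ordinary at all places above $p$ for every $p$ outside a set of upper density $O_\epsilon(n^{-1/9+\epsilon})$.

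\end{document}
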